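# Isogenies at the cusp, and topological automorphic forms on toroidal compactifications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Lurie's realization theorem for $p$-divisible groups across a boundary divisor. We deduce that topological modular forms on the log-étale site of the compactified moduli of elliptic curves can be made functorial in separable isogenies, integrally and with all higher coherences. We also extend topological automorphic forms of every height to toroidal compactifications. This strengthens the main theorem of Hill and Lawson and answers two of their questions.

## 1. Introduction

"Even periodic" means weakly even periodic. All stacks are Deligne–Mumford. For a prime $p$ we put $k=\overline{\mathbb F}_p$ and $W=W(k)$, and $\hat X$ is the $p$-adic completion of $X$.

### 1.1 Known results

Let $\overline{\mathcal M}$ be the compactified moduli stack of elliptic curves, with the log structure given by the cusp. Hill and Lawson realize its universal curve by a hypersheaf of $E_\infty$-rings on the log-étale site, with a map to the sheaf $\mathcal O^{\rm mult}$ of forms of $K$-theory [HL, Theorem 5.17]. They obtain spectra $\mathrm{Tmf}(\Gamma)$, functorial for $\mathrm{GL}_2(\hat{\mathbb Z})$ [HL, Theorems 6.1, 6.2].

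They ask whether $\mathrm{Tmf}$ can be made functorial in separable isogenies (Question 1.3). They also ask whether topological automorphic forms extend to compactified Shimura varieties (Question 1.4). The best results I know of are the following.

* Davies proved functoriality in isogenies of invertible degree over the *smooth* locus [D2, Theorem A].
* Over the cusp, Davies constructed individual Adams operations on $\mathrm{Tmf}[1/n]$ and $\mathrm{Tmf}^\wedge_p$, and an action of $\mathbb F_p^\times$ for odd $p$ [D3]. Composition relations are proved in [D4], away from $2$ and up to a finite level of coherence. Hecke operators over the cusp are left to future work in [D3].
* Davies and Linskens constructed a derived Tate curve and used it to rebuild the étale sheaf on $\overline{\mathcal M}$ [DL].
* Lurie's theorem [EII, D1] gives topological automorphic forms on the *uncompactified* Shimura varieties of type $U(1,n-1)$ [BL].

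I have not been able to consult the recent preprint [GN] on isogenies of oriented elliptic curves, and I use nothing from it.

### 1.2 New results

A stack $X$ that is log-étale over $\overline{\mathcal M}$ is smooth over $\mathbb Z$. It has a reduced cusp divisor $D$, an interior $U=X\setminus D$, and a generalized elliptic curve $\mathcal E$.

Let $\mathrm{Isog}$ be the $(2,1)$-category of such $X$. A morphism $(f,\varphi)\colon X'\to X$ consists of a map $f$ with $f^{-1}U=U'$ and a quasi-isogeny $\varphi\colon\mathcal E'\to f^*\mathcal E$ over $U'$. Locally on $X'$ we require $\varphi=\phi/n$, where $\phi$ is an isogeny and $n\deg\phi$ is invertible. Every separable isogeny qualifies, and $f$ is automatically log-étale (§6.1).

**Theorem A.** *There are functors $\mathcal O^{\rm top},\mathcal K\colon\mathrm{Isog}^{\rm op}\to\mathrm{CAlg}$ and a natural map $\mathcal O^{\rm top}\to\mathcal K$ with the following properties.*

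1. *Both functors are hypersheaves for the log-étale topology.*
2. *For $X=\operatorname{Spec}R$, both values are even periodic, and the map is $R\to\mathcal O(D)$ on $\pi_0$. The formal group of $\mathcal O^{\rm top}(X)$ is that of $\mathcal E$. A morphism $(f,\varphi)$ acts by $f^*$ on $\pi_0$ and by $\varphi$ on formal groups.*
3. *On the étale site of $\overline{\mathcal M}$, $\mathcal O^{\rm top}$ is the Goerss–Hopkins–Miller sheaf. On the log-étale site, $\mathcal K(X)\simeq\mathcal O^{\rm mult}(D)$.*

Restricting to isomorphisms $\varphi$ recovers the statement of [HL, Theorem 5.17]. Like that result, Theorem A is an existence theorem. The construction is independent of theirs, and I do not prove that realizations on the log-étale site are unique.

**Corollary.** *Fix $N\ge1$. Put $\mathsf G=\prod_{\ell\mid N}\mathrm{GL}_2(\mathbb Q_\ell)$ and $\mathsf G_0=\prod_{\ell\mid N}\mathrm{GL}_2(\mathbb Z_\ell)$. For open $K\subset\mathsf G_0$, let $\mathrm{Tmf}(K)$ be the value of $\mathcal O^{\rm top}$ on the modular curve $\overline{\mathcal M}(K)$ over $\mathbb Z[1/N]$.*

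1. *The $E_\infty$-rings $\mathrm{Tmf}(K)$ and their evaluations at the cusps are functorial in all maps of $\mathsf G$-sets $\mathsf G/K'\to\mathsf G/K$. For $K'\lhd K$ we have $\mathrm{Tmf}(K)\simeq\mathrm{Tmf}(K')^{hK/K'}$.*
2. *Adams operations give coherent $E_\infty$-actions of $\mathbb Z[1/N]^\times$ on $\mathrm{Tmf}[1/N]$ and $\mathrm{tmf}[1/N]$. The discrete group $\mathbb Z_p^\times$ acts likewise on $\mathrm{Tmf}^\wedge_p$ for every $p$, including $2$.*
3. *For each prime $\ell$ there is a stable operation on $\mathrm{Tmf}[1/\ell]$ and $\mathrm{tmf}[1/\ell]$ inducing the Hecke operator $\ell T_\ell$ on modular forms.*

Theorem A comes from a theorem valid at all heights. For units $q_1,\dots,q_r$ of a ring, let $\mathrm{Km}(q)$ be the Kummer extension of $(\mathbb Q_p/\mathbb Z_p)^r$ by $\mu_{p^\infty}$. The fibre of its $p^m$-torsion over $p^{-m}e_i$ is the torsor of $p^m$-th roots of $q_i$.

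**Definition.** A *log-versal triple* $(X,D,G)$ consists of a smooth $\mathbb Z_p$-stack $X$ of relative dimension $r$, a divisor $D$ smooth over $\mathbb Z_p$, and a $p$-divisible group $G$ of dimension $1$ and height $r+1$ on $U=X\setminus D$. We require two conditions.

* **(V)** Along nilpotent thickenings of rings in which $p$ is nilpotent, lifts of a point $u$ of $U$ are equivalent to deformations of $u^*G$.
* **(L)** At each $x\in D(k)$, the complete strict local ring has the form $O_x=W[[q_1,q_2-1,\dots,q_r-1]]$, with $D=\{q_1=0\}$ and $G\cong\mathrm{Km}(q)$ over $O_x[1/q_1]$.

A morphism is a log-étale map $f\colon(X',D')\to(X,D)$ with an isomorphism $G'\cong f^*G$.

**Theorem B.** *There are contravariant functors $\mathcal O^{\rm top}_p\to\mathcal K_p$ from log-versal triples to $p$-complete $E_\infty$-rings, both log-étale hypersheaves. For affine $X$ their values are even periodic, and the map is $\mathcal O(\hat X)\to\mathcal O(\hat D)$ on $\pi_0$. The formal group of $\mathcal O_p^{\rm top}(X)$ is naturally the unique extension of $G^\circ$ from $\hat U$ to $\hat X$ that has height one along $D$. When $D=\emptyset$, $\mathcal O^{\rm top}_p$ is Lurie's sheaf.*

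Now let $F$ be an imaginary quadratic field in which $p=u\bar u$ splits. Fix a hermitian space over $F$ of signature $(1,n-1)$, $n\geq2$, with a lattice self-dual at $p$. For a neat level $K$ prime to $p$, let $\mathrm{Sh}(K)$ be the associated Shimura variety over $\mathbb Z_p$, and let $\overline{\mathrm{Sh}}(K)$ be its toroidal compactification. The case $n=3$ is that of Picard modular surfaces.

**Theorem C.** *The Behrens–Lawson sheaf of $p$-complete $E_\infty$-rings on $\mathrm{Sh}(K)$ extends to a hypersheaf on the log-étale site of $\overline{\mathrm{Sh}}(K)$, functorially in prime-to-$p$ Hecke maps. On affines it is even periodic and realizes the one-dimensional summand of the formal group of the universal semi-abelian scheme. Its global sections $\mathrm{Taf}(K)$ admit a spectral sequence*
$$H^s(\overline{\mathrm{Sh}}(K),\omega^w)\Rightarrow\pi_{2w-s}\mathrm{Taf}(K),$$
*and each $\pi_i\mathrm{Taf}(K)$ is a finitely generated $\mathbb Z_p$-module.*

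### 1.3 Method

Modulo $p$, the ordinary locus is the quotient of a perfect Igusa scheme by the automorphism group $J$ of a split $p$-divisible group. We extend this action over the boundary. Perfect rings lift uniquely to the sphere spectrum, and $J$ has a canonical lift. As a result, the gluing data can be encoded in a diagram of *set-valued* functors, and coherence becomes automatic.

Perfect Igusa varieties are due to Caraiani and Scholze [CS]. Howe studied the unipotent action on them for modular curves, including at the cusps [Ho]. Spectral Kummer groups appear in [DL], and spherical group rings are studied through spherical Witt vectors in [CNY]. Condition (L) is modelled on Kato's logarithmic $p$-divisible groups.

## 2. Results used from spectral algebraic geometry

For a connective $p$-complete $E_\infty$-ring $A$, write $\bar A=\pi_0A/p$. Call $A$ *flat* if $A\otimes\mathbb F_p$ is discrete. Then $A$ is a $p$-completed sum of copies of $\mathbb S$. So $\pi_0A$ is torsion-free and $p$-adically complete, $\pi_iA=\pi_0A\otimes\pi_i\mathbb S$, and $\pi_*(A\otimes KU)^\wedge_p=\pi_0A[\beta^{\pm1}]$.

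We use the following results of Lurie.

**(I1)** [EII, Theorem 2.0.8, §§4.3, 6.5]. A $p$-divisible group $\mathbf G$ over $A$ has an identity component $\mathbf G^\circ$. If it is one-dimensional, it has a dualizing line $\omega_{\mathbf G}$, an orientation classifier $\mathrm{Or}(\mathbf G^\circ)$, and a Bott map $\beta\colon\Sigma^2\omega_{\mathbf G}\to\mathrm{Or}(\mathbf G^\circ)$. These commute with base change. The $A$-algebra $\mathrm{Or}(\mathbf G^\circ)$ is complex periodic with formal group $\mathbf G^\circ$, and the linear extension of $\beta$ over it is an equivalence. If $\mathbf G^\circ=\mu_{p^\infty}^\circ$, it is $A\otimes KU$.

**(I2)** [EII, Theorems 3.4.1, 6.0.3, §6.3]. Let $H$ be a one-dimensional $p$-divisible group over a smooth $\mathbb F_p$-algebra $S$. Assume $H$ is nonstationary: no nonzero derivation into a residue field of $S$ deforms $H$ trivially. Then there is a connective Noetherian complete adic $E_\infty$-ring $S^{\rm un}$ with the following property. Continuous maps to a complete adic $A$ classify $p$-divisible groups $\mathbf G$ over $A$ together with an element of
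$$\operatorname{colim}_{\mathfrak a}\{(u\colon S\to\pi_0A/\mathfrak a,\ u^*H\cong\mathbf G_{\pi_0A/\mathfrak a})\},$$
where $\mathfrak a$ runs over finitely generated ideals of definition. The ring $S^{\rm un}[1/p]$ is discrete. The orientation classifier of the universal group is even, with the same $\pi_0$ as $S^{\rm un}$. These orientation classifiers form Lurie's sheaf [D1].

**(I3)** [EII, Example 5.2.7]. A perfect $\mathbb F_p$-algebra $Q$ has a flat lift $\mathbb S_W(Q)$ with $\pi_0=W(Q)$. For connective $p$-complete $A$ we have $\operatorname{Map}(\mathbb S_W(Q),A)\simeq\operatorname{Hom}(Q,\bar A)$.

**(I4)** [EI, §6]. Cartier duality is an anti-equivalence of $p$-divisible groups over $A$. It exchanges $\mu_{p^\infty}$ and $\mathbb Q_p/\mathbb Z_p$.

**(I5)** [EI, Theorem 2.4.1; EII, §7.1]. Strict elliptic curves form a spectral Deligne–Mumford stack $\mathcal M^s$, locally almost of finite presentation over $\mathbb S$. Along square-zero extensions of connective $E_\infty$-rings in which $p$ is nilpotent, deforming a strict elliptic curve is equivalent to deforming its $p$-divisible group.

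## 3. Geometry at the boundary

### 3.1 Kummer parameters

**Lemma 3.1.** *Let $O=W[[t,x_2,\dots,x_r]]$, with maximal ideal $\mathfrak m$, and let $\Lambda=O[1/t]$. Let $G$ be an extension of $(\mathbb Q_p/\mathbb Z_p)^r$ by $\mu_{p^\infty}$ over $\Lambda$. Then $G\cong\mathrm{Km}(q)$ for some $q_i\in\Lambda^\times$. For any such $q$, condition (L) holds if and only if the $d\log q_i$ generate $\Omega^1_{O/p}(\log t)$.*

*Proof.* An extension of $\mathbb Q_p/\mathbb Z_p$ by $\mu_{p^\infty}$ is a compatible system of $\mu_{p^m}$-torsors. We have $\operatorname{Pic}\Lambda=0$, and the groups $\mu_{p^m}(\Lambda)$ are finite. So such extensions are classified by
$$\lim_m\Lambda^\times/(\Lambda^\times)^{p^m}=t^{\mathbb Z_p}\times(1+\mathfrak m).$$
After a change of basis in $\mathrm{GL}_r(\mathbb Z_p)$, the classes of $G$ satisfy $q_1\in t^a(1+\mathfrak m)$ with $a\in\{0,1,p,p^2,\dots\}$, and $q_i\in1+\mathfrak m$ for $i>1$. This proves the first claim.

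The schemes $\mu_{p^m,\Lambda}$ are connected. Hence any isomorphism of $p$-divisible groups between two such extensions preserves $\mu_{p^\infty}$, and it changes the classes by an element of $\mathbb Z_p^\times\times\mathrm{GL}_r(\mathbb Z_p)$. So the span of the $d\log q_i$ modulo $p$ depends only on $G$. Under (L) these forms clearly generate.

Conversely, suppose they generate, with $q$ normalized as above. Then $a=1$, and $(\partial q_i/\partial x_j)_{i,j>1}$ is invertible modulo $\mathfrak m$. So $q_1,q_2-1,\dots,q_r-1$ are coordinates. ∎

By [HL, §2.3], a log-étale map to a smooth pair $(X,D)$ is étale locally given by extracting a root, of invertible order, of an equation of $D$. In particular it is Kummer, and its source is again a smooth pair.

**Lemma 3.2.** *Let $(X,D,G)$ be log-versal. Let $f\colon(X',D')\to(X,D)$ be a map of smooth pairs of the same dimension with $f^{-1}U=U'$. Then $(X',D',f^*G)$ is log-versal if and only if $f$ is log-étale along the special fibre.*

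*Proof.* In the interior this follows from (V). At the boundary, $f$ is log-étale exactly where $f^*\Omega^1_X(\log D)\to\Omega^1_{X'}(\log D')$ is an isomorphism [Kato, 3.12]. Now apply Lemma 3.1 to $\mathrm{Km}(f^*q)$. ∎

### 3.2 The Igusa tower

Put $G_0=\mu_{p^\infty}\times(\mathbb Q_p/\mathbb Z_p)^r$. Its automorphism group scheme over $\mathbb F_p$ is $J=T\rtimes\Pi$, where
$$\Pi=\mathbb Z_p^\times\times\mathrm{GL}_r(\mathbb Z_p),\qquad T=\operatorname{Spec}\mathbb F_p[\Gamma],\qquad\Gamma=(\mathbb Q_p/\mathbb Z_p)^r.$$
An action of $T$ is a grading by $\Gamma$. Call a perfect $\mathbb F_p$-algebra $Q$ with a $J$-action *admissible* if $\operatorname{Spec}Q^T\to\operatorname{Spec}Q^J$ is a $\Pi$-torsor.

Until the end of §4, fix a log-versal triple with $X$ affine. The non-ordinary locus of $U_{\mathbb F_p}$ is cut out by the Hasse invariant. By (L), its closure misses $D$. Its complement in $X_{\mathbb F_p}$ is therefore an affine open $V=\operatorname{Spec}B$ containing $D_{\mathbb F_p}$. Let $I\subset B$ be the ideal of $D$, and put $V^\circ=V\setminus D=\operatorname{Spec}B^\circ$.

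Define three rings:

* $P^\circ$ is the coordinate ring of the $J$-torsor $\operatorname{Isom}(G_0,G)\to V^\circ$.
* $P$ is the integral closure of $B$ in $P^\circ$.
* $P_D=P/\sqrt{IP}$.

They are functorial in the triple.

**Proposition 3.3.** *The action of $J$ on $P^\circ$ induces actions on $P$ and $P_D$. The rings $P^\circ$, $P$ and $P_D$ are admissible, with invariants $B^\circ$, $B$ and $B/I$. Each is the perfection of its ring of $T$-invariants.*

*Proof.* Let $\operatorname{Spec}C_m^\circ\to V^\circ$ be the finite étale torsor that trivializes the connected and étale parts of $G[p^m]$. Let $\operatorname{Spec}P_m^\circ\to\operatorname{Spec}C_m^\circ$ be the $\mu_{p^m}^r$-torsor of splittings of $G[p^m]$. Then $P^\circ=\bigcup P_m^\circ$. The ring $P_m^\circ$ is graded by $\Gamma[p^m]$, with degree-zero part $C_m^\circ$.

Let $C_m$ be the normalization of $B$ in $C_m^\circ$. It is finite over $B$, and its formation commutes with the regular maps $B\to O_x/p$. By (L), the cover splits over each punctured boundary ring. Hence $C_m$ is étale over $B$. It is a torsor because it is one over a dense open set. So $C=\bigcup C_m$ is a $\Pi$-torsor over $B$.

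The $p^m$-th power of any element of $P_m^\circ$ has degree zero. This gives a $C_m^\circ$-algebra map
$$\nu\colon P_m^\circ\to(C_m^\circ)^{1/p^m}.$$

Let $O$ be the complete strict local ring of $C_m$ at a $k$-point. In the interior, (V) and Serre–Tate theory give $O=k[[q_1-1,\dots,q_r-1]]$ and $G=\mathrm{Km}(q)$; put $O^\circ=O$. At the boundary, take the $q_i$ from (L) and put $O^\circ=O[1/q_1]$. In both cases
$$P_m^\circ\otimes_{C_m}O=O^\circ[z_1,\dots,z_r]/(z_i^{p^m}-q_i).$$
The monomials $z^a$ with $0\le a_i<p^m$ are homogeneous of distinct degrees. The map $\nu$ sends them to the elements $q^{a/p^m}$, which form an $O$-basis of $O^{1/p^m}=C_m^{1/p^m}\otimes_{C_m}O$.

The following statements can be checked after these flat base changes, and each is now visible there.

* The map $\nu$ is an isomorphism.
* The subring $C_m^{1/p^m}\subset P_m^\circ$ is stable under the projections to homogeneous components. Its degree-zero part is $C_m$.
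* The radical of $IC_m^{1/p^m}$ is homogeneous, with degree-zero part $IC_m$. Indeed, at a boundary point it is generated by $z_1$.

Since each $C_m$ is normal, $P=\bigcup C_m^{1/p^m}$. So $T$ preserves $P$ and $\sqrt{IP}$, and $\Pi$ preserves them by definition. The $T$-invariants of the three rings are $C\otimes_BB^\circ$, $C$ and $C/IC$. ∎

## 4. The construction on affines

### 4.1 Weighted limits

Let $\mathcal C$ be the $\infty$-category of pairs $(A,\mathbf G)$. Here $A$ is a connective $p$-complete $E_\infty$-ring, and $\mathbf G$ is a $p$-divisible group over $A$ of dimension $1$ and height $r+1$. A morphism is a ring map with an identification of the base change. Such a pair functorially determines a quadruple
$$\Phi(A,\mathbf G)=(A,L,E,\beta),\qquad L=\omega_{\mathbf G},\quad E=\mathrm{Or}(\mathbf G^\circ)^\wedge_p.$$
It consists of a ring, a module, an algebra, and a module map $\beta\colon\Sigma^2L\to E$. Limits of such quadruples are computed on the underlying spectra.

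For a functor $h$ from $\mathcal C$ to spaces, put
$$\Phi(h)=(A(h),L(h),E(h),\beta)=\lim_{c\in\mathcal C,\ y\in h(c)}\Phi(c).$$
If $c$ corepresents $h$, then $\Phi(h)=\Phi(c)$. Colimits in $h$ become limits. We only use small colimits of corepresentable functors, so these limits exist.

The group $G_0$ is defined over $\mathbb S$. We use the following **set-valued** functors:
$$h_U(A,\mathbf G)=\{(u\in U(\bar A),\ u^*G\cong\mathbf G_{\bar A})\},$$
and, for admissible $Q$,
$$h_Q(A,\mathbf G)=\begin{cases}\big(\operatorname{Hom}(Q,\bar A)\times\operatorname{Isom}(G_0,\mathbf G_{\bar A})\big)/J(\bar A)&\text{if }\mathbf G\simeq G_0\text{ over }A,\\ \emptyset&\text{otherwise.}\end{cases}$$
A point of $\operatorname{Spec}P^\circ$ is a pair $(u,\eta\colon G_0\cong u^*G)$. The rule $((u,\eta),\theta)\mapsto(u,\theta\eta^{-1})$ gives the first map in the diagram
$$h_U\longleftarrow h_{P^\circ}\longrightarrow h_P\longleftarrow h_{P_D}.\tag{1}$$
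This diagram lives in an ordinary category and is functorial in $(X,D,G)$. Applying $\Phi$ therefore gives a fully coherent functor of the triple. It remains to compute its values.

### 4.2 The interior

**Lemma 4.1.** *The functor $h_U$ is corepresented by $S^{\rm un}$, where $S=\mathcal O(U)/p$. Moreover $\pi_0S^{\rm un}=\mathcal O(\hat U)$, and $E(h_U)$ is the value of Lurie's sheaf on $U$.*

*Proof.* Condition (V) implies that $G$ is nonstationary, so (I2) applies. By (V), the complete adic rings $\pi_0S^{\rm un}$ and $\mathcal O(\hat U)$ have the same continuous maps to discrete rings. Hence they agree, and the topology is $p$-adic.

Give $A$ the $p$-adic topology. Only ideals $\mathfrak a\supset(p)$ contribute to the colimit in (I2), and these are nilpotent modulo $p$. By (V) the transition maps are bijective. So the colimit is $h_U(A,\mathbf G)$. The orientation classifier is already $p$-complete, since its homotopy groups are. ∎

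### 4.3 Admissible rings

**Lemma 4.2.** *On connective $p$-complete $E_\infty$-rings, the functor $\mathbf J(A)=\operatorname{Aut}_A(G_0)$ is corepresented by the flat ring*
$$\mathcal O(\mathbf J)=\big(\mathbb S_W(C(\Pi,\mathbb F_p))\otimes\mathbb S[\Gamma]\big)^\wedge_p,$$
*where $C(-,-)$ denotes continuous functions.*

*Proof.* We compute the matrix entries of $\operatorname{End}(G_0)$. Maps to an étale $p$-divisible group form a discrete space and can be computed over the reduction of $\bar A$. So $\operatorname{Hom}(\mu_{p^\infty},\mathbb Q_p/\mathbb Z_p)$ is contractible, and $\operatorname{End}(\mathbb Q_p/\mathbb Z_p)=C(\operatorname{Spec}\bar A,\mathbb Z_p)$. By (I4), $\operatorname{End}(\mu_{p^\infty})$ is the same. Finally,
$$\operatorname{Hom}((\mathbb Q_p/\mathbb Z_p)^r,\mu_{p^\infty})=\lim_m\mu_{p^m}(A)^r=\operatorname{Map}(\mathbb S[\Gamma],A).$$
Hence $\mathbf J(A)=C(\operatorname{Spec}\bar A,\Pi)\times\operatorname{Map}(\mathbb S[\Gamma],A)$. Now use (I3). ∎

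**Proposition 4.3.** *Let $Q$ be admissible.*

1. *$E(h_Q)$ is even periodic, and its formal group has height one modulo $p$. Its $\pi_0$ is a $p$-complete subring of $W(Q)$ whose reduction modulo $p$ is $Q^J$.*
2. *$A(h_Q)$ and $L(h_Q)$ are connective, and their $\pi_0$ map isomorphically to $\pi_0E(h_Q)$ and $\pi_2E(h_Q)$. For $i>0$, their $\pi_i$ is killed by $|\pi_i\mathbb S|$.*
3. *For an equivariant inclusion $Q\subset Q'$ of admissible rings, $\pi_0E(h_Q)=W(Q)\cap\pi_0E(h_{Q'})$.*

*Proof.* Let $\mathbf J(A)$ act on $\operatorname{Hom}(Q,\bar A)$ through $J(\bar A)$. There is a natural map
$$\big(\operatorname{Hom}(Q,\bar A)\times\operatorname{Isom}_A(G_0,\mathbf G)\big)_{h\mathbf J(A)}\longrightarrow h_Q(A,\mathbf G).$$
Either both sides are empty, or a choice of $G_0\simeq\mathbf G$ identifies both with $\operatorname{Hom}(Q,\bar A)$. So this map is an equivalence.

The bar construction thus writes $h_Q$ as a geometric realization. By (I3) and Lemma 4.2, its $n$-th term is corepresented by $(A^n,G_0)$, where
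$$A^n=\big(\mathbb S_W(Q)\otimes\mathcal O(\mathbf J)^{\otimes n}\big)^\wedge_p$$
is flat. Hence $\Phi(h_Q)=\operatorname{Tot}(A^\bullet,L^\bullet,E^\bullet,\beta)$, with $L^n\simeq A^n$ and $E^n\simeq(A^n\otimes KU)^\wedge_p$.

Put $M_w^\bullet=\pi_{2w}E^\bullet$. This is a complex of torsion-free $p$-complete groups. Its reduction modulo $p$ is the standard complex computing $H^*(J,Q\otimes\chi^w)$. Here $\chi$ is the character of $J$ on $\omega_{G_0}$, which is trivial on $T$.

Since $T$ is diagonalizable, taking $T$-invariants is exact. Therefore
$$H^*(J,Q\otimes\chi^w)=H^*(\Pi,Q^T\otimes\chi^w).$$
By faithfully flat descent along the $\Pi$-torsor, this vanishes in positive degrees. In degree zero it is the $w$-th power of an invertible $Q^J$-module.

For $s>0$, the group $H^s(M_w^\bullet)$ is derived $p$-complete, and its reduction modulo $p$ embeds in $H^s(M_w^\bullet/p)=0$. So it vanishes. It follows that $H^0(M_w^\bullet)$ is torsion-free and $p$-complete, with reduction $H^0(M_w^\bullet/p)$.

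The spectral sequence of the totalization is thus concentrated on its zero line. So $E(h_Q)$ is even and $\pi_{2w}E(h_Q)=H^0(M_w^\bullet)$. Invertibility of these modules and weak periodicity can be checked modulo $p$, where they hold. The height can be checked over $E^0$, because $\operatorname{Spec}Q\to\operatorname{Spec}Q^J$ is surjective. This proves (1).

We have $\pi_iA^\bullet=M_0^\bullet\otimes\pi_i\mathbb S$ and $\pi_iL^\bullet=M_1^\bullet\otimes\pi_i\mathbb S$. By universal coefficients, these complexes also have cohomology only in degree zero. This gives (2).

Finally, $\pi_0E(h_Q)$ is the equalizer of $W(Q)\rightrightarrows\pi_0A^1$. Passing from $Q$ to $Q'$ is injective on $\pi_0A^1$, since it is injective modulo $p$. This gives (3). ∎

### 4.4 Identifying the rings

Let $\mathcal B\subset\mathcal B^\circ$ be the rings of functions on the open formal subschemes of $\hat X$ with special fibres $V$ and $V^\circ$.

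**Proposition 4.4.** *Applying $\pi_0E$ to diagram (1) gives the restriction maps*
$$\mathcal O(\hat U)\longrightarrow\mathcal B^\circ\longleftarrow\mathcal B\longrightarrow\mathcal O(\hat D).$$

*Proof.* Modulo $p$, the map $\mathcal O(\hat U)\to\pi_0E(h_{P^\circ})$ is restriction to $V^\circ$. So it extends uniquely to $\mathcal B^\circ$. The extension is an isomorphism modulo $p$ between torsion-free $p$-complete rings, hence an isomorphism.

Let $\iota\colon\mathcal B^\circ\to W(P^\circ)$ be the resulting inclusion. By construction, the tautological isomorphism $G_0\cong G$ over $P^\circ$ lifts to an isomorphism $G_0\cong\iota^*G$.

We claim that $\iota(\mathcal B)\subset W(P)$. Let $y$ be a $k$-point of $\operatorname{Spec}C$ over $x\in D(k)$, with $C=P^T$ as before. Put $Q^+=(O_x/p)_{\rm perf}$ and $Q=Q^+[1/q_1]$. The point $y$ lifts uniquely to a map $C\to O_x/p$. Passing to perfections gives $y\colon P^\circ\to Q$.

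An element of $P^\circ$ lies in $P$ if all its images under such maps lie in $Q^+$. Indeed, a suitable $p$-power of it is then a function on some $\operatorname{Spec}C_m^\circ$ with no pole at the boundary.

Consider the Frobenius lift on $O_x$ with $q_i\mapsto q_i^p$. It gives a map
$$\sigma\colon O_x\to W(Q^+),\qquad q_i\mapsto[q_i].$$
Over $W(Q)$ we have $\sigma^*G=\mathrm{Km}([q])$, which is split by the roots $[q_i^{1/p^m}]$. Modulo $p$, this splitting gives an isomorphism $G_0\cong G_Q$. It differs from the one defined by $y$ by an element of $J(Q)$. Since $Q$ is a domain, $J(Q)=\Pi$, and this element lifts to $W(Q)$.

So the points defined by $\sigma$ and by $W(y)\circ\iota$ give the same deformation of $G_Q$. By (V) they are equal. Thus $W(y)\iota(\mathcal B)\subset W(Q^+)$ for all $y$. Applying the criterion above to each Witt component proves the claim.

By Proposition 4.3(3), $\mathcal B\subset\pi_0E(h_P)$. This inclusion is an isomorphism modulo $p$, so it is an equality.

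The ring $P_D$ embeds in the product of the copies of $k$ indexed by the points $y$. For each $y$, the composite $\mathcal B\to W(P_D)\to W(k)$ factors through $\sigma$ and sends $q_1$ to $0$. So $\mathcal B\to\pi_0E(h_{P_D})$ factors through $\mathcal O(\hat D)$. The induced map is an isomorphism modulo $p$, hence an isomorphism. ∎

## 5. Proof of Theorem B

For affine $X$ define
$$(A_p(X),L_p(X),\mathcal O_p^{\rm top}(X),\beta)=\Phi(h_U)\times_{\Phi(h_{P^\circ})}\Phi(h_P),\qquad\mathcal K_p(X)=E(h_{P_D}).\tag{2}$$
Diagram (1) supplies the functoriality and the map $\mathcal O_p^{\rm top}\to\mathcal K_p$. If $D=\emptyset$ then $P=P^\circ$, so we recover Lurie's sheaf.

**Homotopy groups.** A map of even periodic rings induces a base change isomorphism on each $\pi_{2w}$. By Proposition 4.4, the modules $\pi_{2w}E(h_U)$ and $\pi_{2w}E(h_P)$ therefore glue to the $w$-th power of a line bundle $\omega$ on $\hat X$. Since $\hat X$ is affine, the Čech complex of this two-element cover has no $H^1$. The Mayer–Vietoris sequence shows that $\mathcal O_p^{\rm top}(X)$ is even periodic with $\pi_{2w}=\omega^w(\hat X)$. The identification of $\pi_0$ is natural, because it is natural on $\hat U$ and restriction to $\hat U$ is injective.

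**Formal groups.** The formal group restricts naturally to $G^\circ$ on $\hat U$, and it has height one over $V$. Height-one formal groups on $\operatorname{Spf}\mathcal B$ are equivalent to rank-one $\mathbb Z_p$-local systems on $V$. Restriction of local systems from the normal scheme $V$ to the dense open $V^\circ$ is fully faithful. So such an extension of $G^\circ$ is unique up to unique isomorphism.

**Lemma 5.1.** *On the affine log-étale site of a smooth pair over $\mathbb Z$ or $\mathbb Z_p$, the presheaves $Y\mapsto\mathcal O(Y)$ and $Y\mapsto\mathcal O(D_Y)$, and their reductions modulo $p$, are sheaves with no higher cohomology on any object.*

*Proof.* The topology is the Kummer étale topology, in which $\mathcal O$ is a sheaf [HL, §2.4]. The functions vanishing at all points of the boundary form a subsheaf $\mathcal I$.

Let $\epsilon$ be the projection to the étale site of $Y$. The stalks of $R^s\epsilon_*\mathcal F$ are continuous cohomology groups of a profinite group whose finite quotients have order invertible at the point [Il, §4]. They vanish for $s>0$ if $\mathcal F$ is an $\mathcal O$-module. Since $\epsilon_*\mathcal O$ and $\epsilon_*\mathcal I$ are coherent, $\mathcal O$ and $\mathcal I$ are acyclic on affines. The long exact sequences for $\mathcal O/\mathcal I$ and for multiplication by $p$ give the rest. ∎

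**Descent.** Over an affine $X$, the homotopy presheaves of $\mathcal O_p^{\rm top}/p$ and $\mathcal K_p/p$ are summands of finite sums of the presheaves in Lemma 5.1. A presheaf of spectra whose homotopy presheaves are acyclic sheaves is a hypersheaf, by the hypercohomology spectral sequence (as in [HL, §4.4]). By $p$-completeness, $\mathcal O_p^{\rm top}$ and $\mathcal K_p$ are hypersheaves on affines.

Extend both functors to all triples by right Kan extension. By Lemma 3.2, the category of affine triples over $(X,D,G)$ is equivalent to the affine log-étale site of $X$. So on the log-étale site of $X$, this is the usual extension of a hypersheaf from the basis of affines. This proves Theorem B. ∎

## 6. Proof of Theorem A

### 6.1 The $p$-adic sheaves

For $X\in\mathrm{Isog}$, the triple $(X_{\mathbb Z_p},D_{\mathbb Z_p},\mathcal E[p^\infty])$ is log-versal. By Lemma 3.2 it suffices to check this for $\overline{\mathcal M}$. There (V) is the Serre–Tate theorem, and (L) holds because the $p$-divisible group of the Tate curve is $\mathrm{Km}(q)$ [DR, VII].

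A morphism $(f,\varphi)$ induces an isomorphism of $p$-divisible groups on each component that meets characteristic $p$. The other components have empty $p$-completion, and we discard them at the prime $p$. Lemma 3.2 shows that $f$ is log-étale at all points of positive characteristic, hence everywhere. We thus obtain functors $\mathcal O_p^{\rm top}\to\mathcal K_p$ on $\mathrm{Isog}$.

Homomorphisms of semi-abelian schemes over a normal base extend uniquely from a dense open set [FC, I.2.7]. Applying this to an isogeny and its dual shows that $\varphi$ induces an isomorphism of formal groups over all of $X'$. By the uniqueness in Theorem B, the formal group of $\mathcal O_p^{\rm top}(X)$ is naturally that of $\mathcal E$.

Finally, a separable isogeny $\mathcal E'\to f^*\mathcal E$ has invertible degree. Otherwise, over the ring $k[[x]]$ at some interior point of characteristic $p$, the curve $\mathcal E'$ would contain an étale subgroup of order $p$. It would then be ordinary, and $\mathcal E'[p]$ would split. Its Serre–Tate parameter $1+x$ would be a $p$-th power, which is false.

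### 6.2 A uniform torsion bound

The connective terms of (2) let us glue in the rational part without making choices.

**Lemma 6.1.** *Let $X\in\mathrm{Isog}$ be affine. For each $i\ne0$, the groups $\pi_iA_p(X)$ and $\pi_iL_p(X)$ are killed by a positive integer independent of $p$. The maps*
$$\pi_0A_p(X)\to\pi_0\mathcal O_p^{\rm top}(X),\qquad\pi_0L_p(X)\to\pi_2\mathcal O_p^{\rm top}(X)$$
*are surjective, with kernels killed by $2$.*

*Proof.* Lift $U=\operatorname{Spec}R_U$ to an étale map $\operatorname{Spec}\mathbf R\to\mathcal M^s$. By (I5), each $\pi_i\mathbf R$ is a finitely generated $R_U$-module. The $p$-divisible group of the universal curve gives a map $\rho\colon A(h_U)\to\mathbf R^\wedge_p$, which is an isomorphism on $\pi_0$. We first show that $\rho$ is an equivalence.

Let $A$ be connective and truncated, with $p$ nilpotent. Then $A\to\bar A$ is a finite composite of square-zero extensions. By étaleness and (I5), a map $\mathbf R\to A$ is the same as a point of $U(\bar A)$ with a deformation of its $p$-divisible group to $A$. So $\rho$ induces an equivalence on spaces of maps to $A$.

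Taking for $A$ the trivial square-zero extensions of $R_U/p$ shows that the cotangent complex of $\rho$ vanishes after base change to $R_U/p$. Suppose the cofibre of $\rho$ had a lowest nonzero homotopy group. It would lie in positive degree and be finitely generated. It would also be the lowest homotopy group of the cotangent complex [HA, 7.4.3.1], so it would vanish modulo $p$. This contradicts Nakayama's lemma.

By (I2), $(\pi_i\mathbf R)^\wedge_p$ is now torsion for all $p$ and all $i>0$. So the $\mathbb Z$-torsion-free quotient of $\pi_i\mathbf R$ vanishes modulo every prime. It is zero, because every closed point of $U$ has positive characteristic. By finite generation, one integer kills $\pi_i\mathbf R$. That integer kills $\pi_iA(h_U)$ and $\pi_iL(h_U)$ for all $p$.

The other two corners of (2) are handled by Proposition 4.3(2). The Mayer–Vietoris sequence now gives the lemma. In degree zero the kernels are quotients of $\pi_1A(h_{P^\circ})$ and $\pi_1L(h_{P^\circ})$, which are killed by $|\pi_1\mathbb S|=2$. ∎

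### 6.3 The arithmetic square

Let $X=\operatorname{Spec}R$, and let $\omega$ be the module of invariant differentials of $\mathcal E$. Take the product over all $p$ of the quadruples (2) and rationalize. Call the result $(A_{\mathbb A},L_{\mathbb A},E_{\mathbb A},\beta)$.

By Lemma 6.1, $A_{\mathbb A}$ and $L_{\mathbb A}$ are **discrete**. They equal $(\prod_pR^\wedge_p)_{\mathbb Q}$ and $(\prod_p\omega^\wedge_p)_{\mathbb Q}$. Pairs consisting of a discrete ring and a discrete module form an ordinary category. So the evident map
$$(R_{\mathbb Q},\omega_{\mathbb Q})\to(A_{\mathbb A},L_{\mathbb A})$$
is coherently natural on the affine objects of $\mathrm{Isog}$.

Let $E_{\mathbb Q}=\bigoplus_{w\in\mathbb Z}\Sigma^{2w}\omega_{\mathbb Q}^w$ be the periodic localization of $\operatorname{Sym}_{R_{\mathbb Q}}(\Sigma^2\omega_{\mathbb Q})$. It is initial among $R_{\mathbb Q}$-algebras $E$ with a map $\Sigma^2\omega_{\mathbb Q}\to E$ whose $E$-linear extension is an equivalence. Hence $\beta$ gives a natural map $E_{\mathbb Q}\to E_{\mathbb A}$. Define
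$$\mathcal O^{\rm top}(X)=E_{\mathbb Q}\times_{E_{\mathbb A}}\prod_p\mathcal O_p^{\rm top}(X).$$
By Proposition 4.3(2), the same construction applies to the quadruples $\Phi(h_{P_D})$ and the pair $(\mathcal O(D),\omega|_D)$. This defines $\mathcal K(X)$ and the natural map $\mathcal O^{\rm top}(X)\to\mathcal K(X)$.

For a torsion-free abelian group $M$, the sequence
$$0\to M\to M_{\mathbb Q}\oplus\prod_pM^\wedge_p\to\Big(\prod_pM^\wedge_p\Big)_{\mathbb Q}\to0$$
is exact. So both rings are even periodic, with $\pi_{2w}$ equal to $\omega^w$ and $\omega^w|_D$ respectively. Also $\mathcal O^{\rm top}(X)^\wedge_p=\mathcal O_p^{\rm top}(X)$.

Over $R_{\mathbb Q}$, the identification $\pi_2\cong\omega$ comes from a unique isomorphism between the formal groups of $\mathcal O^{\rm top}(X)$ and $\mathcal E$. Over $\pi_0E_{\mathbb A}$ it agrees with the product of the $p$-adic isomorphisms, because the derivatives agree. By the exact sequence it is defined over $R$. It is natural because its derivative is. This proves (2).

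Lemma 5.1 gives hyperdescent on affines. Extend to $\mathrm{Isog}$ by right Kan extension. Any object $(Y,f,\varphi)$ over $X$ is isomorphic, through $\varphi$, to $Y$ equipped with the curve $f^*\mathcal E$. So the affine objects over $X$ form its affine log-étale site, and (1) follows as in §5.

### 6.4 The identifications

A sheaf of $E_\infty$-rings on the étale site of $\overline{\mathcal M}$ that defines natural elliptic cohomology theories is equivalent to the Goerss–Hopkins–Miller sheaf [D5, Theorem A]. This gives the first half of (3).

Let $X_0=\operatorname{Spec}\mathbb Z[j^{-1},(1-1728j^{-1})^{-1}]$ be the étale chart of [HL, §3.1]. Negation makes it a $C_2$-torsor over a neighbourhood of the cusp in $\overline{\mathcal M}$. The ring $\mathcal K(X_0)$ has $\pi_0=\mathbb Z$ and formal group $\hat{\mathbb G}_m$, with $C_2$ acting by inversion.

The Goerss–Hopkins–Miller theorem at height one [EII, §5] gives equivariant equivalences $KU^\wedge_p\simeq\mathcal K(X_0)^\wedge_p$ respecting the formal groups. Rationally, $KU$ is a localization of the free algebra on the sign representation in degree two. So an equivariant map from $KU$ to a rational $E_\infty$-ring is determined up to equivariant homotopy by the image of the Bott class. Any unit of degree two negated by $C_2$ can be that image. The arithmetic square now gives an equivariant equivalence $KU\simeq\mathcal K(X_0)$.

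For affine log-étale $X$, put $\tilde X=X\times_{\overline{\mathcal M}}X_0$. Its boundary $\tilde D\to D$ is the $C_2$-torsor splitting the torus $\mathcal E^{\rm sm}|_D$. Let $\mathbb S_{\tilde D}$ be the étale $\mathbb S$-algebra lifting $\mathcal O(\tilde D)$. Maps out of $\mathbb S_{\tilde D}$ are determined by $\pi_0$, up to contractible choice [HA, §7.5]. We obtain natural maps
$$(KU\otimes\mathbb S_{\tilde D})^{hC_2}\longrightarrow\mathcal K(\tilde X)^{hC_2}\longleftarrow\mathcal K(X).$$
The first is an equivalence before taking fixed points. The second is an equivalence by Galois descent on homotopy groups. The left-hand term is $\mathcal O^{\rm mult}(D)$ [HL, §4.5]. This proves Theorem A. ∎

## 7. Proof of the Corollary

**Lemma 7.1.** *Let $X\in\mathrm{Isog}$ with $N$ invertible on $X$. Let $g\colon U\to\mathcal M(K)$ classify a curve related to $\mathcal E$ by a quasi-isogeny as in §1.2. Then $g$ extends, uniquely up to unique isomorphism, to a map $X\to\overline{\mathcal M}(K)$. The extension sends $D$ to the cusps.*

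*Proof.* Uniqueness holds because $X$ is normal and the target has finite diagonal. So we may assume $X$ is affine. Since $\overline{\mathcal M}(K)$ is finite over $\overline{\mathcal M}[1/N]$ and $X$ is normal, it suffices to extend the map to $\overline{\mathcal M}$.

At a closed boundary point, the complete strict local ring is $W[[t]]$, and $\mathcal E=\mathrm{Tate}(t^e)$. After rescaling the quasi-isogeny, the new curve is a quotient of $\mathcal E$ by a finite étale subgroup over $W[[t]][1/t]$. Dividing by the part $\mu_a$ lying in the torus gives $\mathrm{Tate}(t^{ae})$. The remaining subgroup is constant and cyclic, generated by a root $q'$ of $t^{ae}$. So the quotient is $\mathrm{Tate}(q')$, where $q'$ is a unit times a positive power of $t$. Thus the extension exists over $W[[t]]$.

Let $Z$ be the normalization of $X\times\overline{\mathcal M}$ in the graph of $g$. Its formation commutes with passage to the complete strict local rings of $X$. Over each of them, $Z$ is the graph of an extension. Hence $Z\to X$ is an isomorphism. ∎

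(1) The stack $\mathcal M(K)$ classifies elliptic curves up to isogenies of degree dividing a power of $N$, together with a section of
$$\operatorname{Isom}\Big(\prod_{\ell\mid N}\mathbb Q_\ell^2,\ \prod_{\ell\mid N}V_\ell\mathcal E\Big)\times^{\mathsf G}\mathsf G/K.$$
The standard lattice selects the universal curve within its isogeny class. This description is functorial in the $\mathsf G$-set $\mathsf G/K$. So maps of $\mathsf G$-sets give maps of open modular curves with quasi-isogenies, compatibly with composition.

Lemma 7.1 extends this to a functor $\mathsf G/K\mapsto\overline{\mathcal M}(K)$ with values in $\mathrm{Isog}$. Now apply Theorem A. For $K'\lhd K$, the log-étale Čech nerve is the bar construction of $K/K'$ [HL, §3.6], so descent gives the fixed-point formula.

(2) The group $\mathbb Z[1/N]^\times$ acts on the object $\overline{\mathcal M}[1/N]$ by $\lambda\mapsto(\mathrm{id},[\lambda])$. The value of $\mathcal O^{\rm top}$ there is $\mathrm{Tmf}[1/N]$ [HL, Theorem 6.1], and $\lambda$ acts on $\omega^w$ by $\lambda^w$. Taking connective covers gives the action on $\mathrm{tmf}[1/N]$. For $\mathbb Z_p^\times$, apply Theorem B to the scalar automorphisms of $\mathcal E[p^\infty]$.

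(3) Take $N=\ell$. Let $K_1\subset K_0\subset\mathsf G_0$ be the subgroups of full level $\ell$ and of level $\Gamma_0(\ell)$. The universal isogeny $\phi_C\colon\mathcal E\to\mathcal E/C$ gives a map $\mathrm{Tmf}[1/\ell]\to\mathrm{Tmf}(K_0)$. Compose it with the transfer
$$\mathrm{Tmf}(K_0)=\mathrm{Tmf}(K_1)^{hK_0/K_1}\to\mathrm{Tmf}(K_1)^{h\mathsf G_0/K_1}=\mathrm{Tmf}[1/\ell].$$
After restriction to level $K_1$, the transfer is the sum over cosets. So on modular forms the composite is $f\mapsto\sum_C\phi_C^*f(\mathcal E/C)=\ell T_\ell f$. It passes to connective covers. ∎

## 8. Proof of Theorem C

The variety $U=\mathrm{Sh}(K)$ carries an abelian scheme $\mathcal A$ of dimension $n$, with an $\mathcal O_F$-action and a prime-to-$p$ polarization. The group $G=\mathcal A[u^\infty]$ has dimension $1$ and height $n$. The polarization identifies $\mathcal A[\bar u^\infty]$ with the Cartier dual $G^\vee$. Condition (V) follows from the Serre–Tate theorem [BL, Chapter 7], and the Behrens–Lawson sheaf is Lurie's sheaf for $G$.

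We use the following facts about $X=\overline{\mathrm{Sh}}(K)$ from [Lan, Theorem 6.4.1.1, §6.4.3].

* **(S1)** $X$ is smooth and proper over $\mathbb Z_p$. Its boundary $D$ is a relative normal crossings divisor, with strata indexed by cones. In signature $(1,n-1)$ every nonzero cone is a ray. So $D$ is smooth and no subdivision has to be chosen.
* **(S2)** $\mathcal A$ extends, with its action and polarization, to a semi-abelian scheme. Its toric part is nonzero exactly along $D$.
* **(S3)** The Kodaira–Spencer pairing, formed using the polarization, extends to a surjection $\omega_{\mathcal A}\otimes\omega_{\mathcal A}\to\Omega^1_X(\log D)$.
* **(S4)** Prime-to-$p$ Hecke maps, with their $\mathcal O_F$-linear prime-to-$p$ quasi-isogenies, extend to the compactifications and preserve boundaries.

**Proposition 8.1.** *The triple $(X,D,G)$ is log-versal.*

*Proof.* We must check (L). Let $x\in D(k)$, let $t\in O_x$ be an equation of $D$, and put $\Lambda=O_x[1/t]$.

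Let $a\ge1$ be the $\mathcal O_F$-rank of the character group of the toric part of $\mathcal A_x$. The abelian part has dimension $n-2a$. Both $\mathcal A_x[u^\infty]$ and $\mathcal A_x[\bar u^\infty]$ therefore have height $a+(n-2a)=n-a$. Their dimensions are $1$ and $n-1$, since the two summands of $\operatorname{Lie}\mathcal A$ have constant rank. Dimension is at most height, so $a=1$. It follows that the identity components are $\mu_{p^\infty}$ and $\mu_{p^\infty}^{n-1}$.

Over the strictly henselian ring $O_x$, the identity components of $\mathcal A[u^m]$ and $\mathcal A[\bar u^m]$ are finite flat with multiplicative special fibre. So they are $\mu_{p^m}$ and $\mu_{p^m}^{n-1}$. Their canonical invariant differentials give a basis $e_0;e_1,\dots,e_{n-1}$ of $\omega_{\mathcal A}$ over $O_x/p$.

Over $\Lambda$ we get embeddings $\mu_{p^\infty}\hookrightarrow G$ and $\mu_{p^\infty}^{n-1}\hookrightarrow G^\vee$. Dualizing the second gives
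$$0\to\mu_{p^\infty}\to G\to(\mathbb Q_p/\mathbb Z_p)^{n-1}\to0.$$
The composite is zero by connectedness, and the sequence is exact by counting ranks. By Lemma 3.1, after a change of basis we have $G=\mathrm{Km}(q_1,\dots,q_{n-1})$.

Over $\Lambda/p$, the Kodaira–Spencer pairing of $\mathcal A$ is that of $\mathcal A[p^\infty]=G\times G^\vee$. For a Kummer extension it is given by $d\log$ of the parameters [Katz, Theorem 3.7.1; FC, III.9]. So for $i\geq1$ it sends $e_0\otimes e_i$ and $e_i\otimes e_0$ to $\pm d\log q_i$, and it kills the other basis tensors. By (S3), the $d\log q_i$ generate $\Omega^1_{O_x/p}(\log t)$. Lemma 3.1 gives (L). ∎

Theorem B now provides the sheaf. The $u$-summand of the formal group of $\mathcal A$ extends $G^\circ$ and has height one along $D$, so it is the formal group realized.

A Hecke map induces an isomorphism on $G$. By Lemma 3.2 it is log-étale along the special fibre, hence everywhere by properness. So it is a morphism of log-versal triples. Compatibility with composition can be checked on the dense interior. This gives the functoriality.

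Finally, the descent spectral sequence has $E_2$-term $H^s(\hat X,\omega^w)$. By the theorem on formal functions this is $H^s(X,\omega^w)$. These groups are finitely generated over $\mathbb Z_p$ and vanish for $s\ge n$. Hence each $\pi_i\mathrm{Taf}(K)$ is finitely generated. ∎

## References

* [BL] M. Behrens, T. Lawson, *Topological automorphic forms*, Mem. Amer. Math. Soc. 204 (2010).
* [CNY] S. Carmeli, T. Nikolaus, A. Yuan, *Maps between spherical group rings*, preprint, 2024.
* [CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of compact unitary Shimura varieties*, Ann. of Math. 186 (2017).
* [D1] J. M. Davies, *On Lurie's theorem and applications*, arXiv:2007.00482.
* [D2] J. M. Davies, *Hecke operators on topological modular forms*, Adv. Math. 452 (2024).
* [D3] J. M. Davies, *Constructing and calculating Adams operations on dualisable topological modular forms*, arXiv:2104.13407.
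* [D4] J. M. Davies, *Uniqueness of real ring spectra up to higher homotopy*, Ann. K-Theory (2024).
* [D5] J. M. Davies, *Elliptic cohomology is unique up to homotopy*, J. Aust. Math. Soc. (2023), arXiv:2106.07676.
* [DL] J. M. Davies, S. Linskens, *On the derived Tate curve and global smooth Tate K-theory*, arXiv:2503.04494.
* [DR] P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).
* [EI] J. Lurie, *Elliptic Cohomology I: Spectral Abelian Varieties*.
* [EII] J. Lurie, *Elliptic Cohomology II: Orientations*, 2018.
* [FC] G. Faltings, C.-L. Chai, *Degeneration of Abelian Varieties*, Springer, 1990.
* [GN] D. Grossman-Naples, *Isogenies of oriented elliptic curves*, arXiv:2610.30376.
* [HA] J. Lurie, *Higher Algebra*, 2017.
* [HL] M. Hill, T. Lawson, *Topological modular forms with level structure*, Invent. Math. 203 (2016), 359–416.
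* [Ho] S. Howe, *A unipotent circle action on p-adic modular forms*, Trans. Amer. Math. Soc. Ser. B 7 (2020).
* [Il] L. Illusie, *An overview of the work of K. Fujiwara, K. Kato, and C. Nakayama on logarithmic étale cohomology*, Astérisque 279 (2002).
* [Kato] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in Algebraic Analysis, Geometry, and Number Theory, 1989.
* [Katz] N. Katz, *Serre–Tate local moduli*, Lecture Notes in Math. 868 (1981).
* [Lan] K.-W. Lan, *Arithmetic Compactifications of PEL-Type Shimura Varieties*, Princeton University Press, 2013.
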